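\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=28mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\sC}{\mathscr C}
\newcommand{\Cloc}{\widetilde{\mathscr C}_{w,v}}
\newcommand{\Rwv}{\mathring{\mathcal B}_{v,w}}
\newcommand{\Kcl}{K_{\mathrm{cl}}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\bfi}{\mathbf i}
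\newcommand{\bfe}{\mathbf e}
\newcommand{\bfx}{\mathbf x}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\hy}{\hat y}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\begin{document}
\title[Open Richardson varieties in Kac--Moody type]
{Monoidal categorification of open Richardson varieties
in symmetrizable Kac--Moody type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be any quiver Hecke algebra of symmetrizable Kac--Moody type,
over any field, and let $v\leq w$. We prove that the localization of
$\sC_{w,v}$ at its central determinantial modules is a monoidal
categorification of the quantum cluster algebra of M\'enard's seed,
whose classical limit is the coordinate ring of the open Richardson
variety. In particular, these coordinate rings are locally acyclic
cluster algebras, and the cluster monomials of a quantum unipotent
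coordinate ring are real simple modules also over nonsymmetric quiver
Hecke algebras. Before localization, the Grothendieck ring is the
quantum upper cluster algebra with noninvertible frozen variables.
An example in type $A_{11}$ shows that this ring need not be generated
by real simple modules, so the localization cannot be omitted.
\end{abstract}
\maketitle

\section{Introduction}

An abelian monoidal category is a \emph{monoidal categorification} of
a cluster algebra if its Grothendieck ring is that algebra and all
cluster monomials are classes of real simple objects \cite{HL}.
A simple object is \emph{real} when its square is again simple. In the
quantum setting, classes are compared up to powers of $q^{1/2}$.
Kang--Kashiwara--Kim--Oh \cite{KKKO} proved that, over a symmetric
quiver Hecke algebra, the category $\sC_w$ categorifies the quantum
unipotent coordinate ring in this sense.

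For an arbitrary quiver Hecke algebra $R$ and $v\leq w$,
Kashiwara--Kim--Oh--Park defined a subcategory
$\sC_{w,v}\subset\sC_w$ and its localization $\Cloc$
\cite{KKOP18,KKOP23}. In the introduction of \cite{KKOP18} they stated
the expectation that $\sC_{w,v}$ is a monoidal categorification of a
quantization of the cluster algebra that Leclerc \cite{Le} attached to
the open Richardson variety $\Rwv$. Bi \cite{Bi1} proved that $\Cloc$
categorifies $\CC[\Rwv]$ in finite type $ADE$ at $q=1$, using the seed
$\Sigma_{w,v}$ of M\'enard \cite{Me}. In symmetric Kac--Moody type,
monoidal seeds in $\sC_{w,v}$ were later constructed by Bi \cite{Bi2}
and by Kashiwara--Kim--Oh--Park \cite{KKOP26}. The paper \cite{Bi2}
embeds the quantum cluster algebra in the Grothendieck ring, and proves
equality after localization in finite type $ADE$. On the geometric
side, $\CC[\Rwv]$ is a cluster algebra in finite type
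\cite{CGGLSS,GLSBS,GLSB}, and Bao--Ye \cite{BY} showed that it is an
\emph{upper} cluster algebra in every symmetrizable type.

We remove the restrictions on both the Cartan matrix and the quiver
Hecke algebra. Put $\KK=\ZZ[q^{\pm1/2}]$. Write $K_q$ for the
Grothendieck ring with scalars extended to $\KK$, and $\Kcl$ for its
complexified specialization at $q=1$. The symbols $\cA$ and $\cU$
denote the cluster algebra and the upper cluster algebra with
noninvertible frozen variables. A superscript $\loc$ means that these
variables are inverted. Let $\Sigma^q_{w,v}$ be the quantum lift of
$\Sigma_{w,v}$.

\begin{theorem}\label{thm:main}
Let $R$ be a quiver Hecke algebra of symmetrizable Kac--Moody type,
with arbitrary parameters and base field, and let $v\leq w$.
\begin{enumerate}
\item We have $K_q(\sC_{w,v})=\cU(\Sigma^q_{w,v})$. Every quantum
cluster monomial is the class of a real simple module in $\sC_{w,v}$,
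up to a power of $q^{1/2}$.
\item The category $\Cloc$ is a monoidal categorification of
\[
 K_q(\Cloc)=\cA^{\loc}(\Sigma^q_{w,v})=\cU^{\loc}(\Sigma^q_{w,v}),
\]
where cluster monomials may have arbitrary frozen exponents.
\item We have $\Kcl(\Cloc)=\cA^{\loc}(\Sigma_{w,v})\simeq\CC[\Rwv]$,
and this cluster algebra is locally acyclic.
\end{enumerate}
\end{theorem}

Without localization, the expectation of \cite{KKOP18} fails already
in finite type $A$.

\begin{theorem}\label{thm:counter}
In type $A_{11}$, over $\CC$, there are $v\leq w$ such that the classes
of real simple modules do not generate $\Kcl(\sC_{w,v})$. Hence
$\sC_{w,v}$ is not a monoidal categorification of any classical or
quantum cluster algebra.
\end{theorem}

The proof of Theorem~\ref{thm:main} has two main steps. The first is
the case $v=e$ for arbitrary $R$ (Theorem~\ref{thm:ambient}). Cluster
monomials are known to be dual canonical in symmetrizable type
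\cite{Qin20,Mc}, and McNamara \cite{Mc} also treats reduction modulo
$p$ for symmetric algebras with an automorphism. These results do not
cover a nonsymmetric $R$, whose simple modules need not give the dual
canonical basis. We use Webster's unfurling \cite{We} to produce
$R$-modules with the required characters, and then show that they are
simple.

The second step compares the four pairs $(w,v)$, $(ws,v)$, $(w,vs)$
and $(ws,vs)$, for a simple reflection $s$, inside one unipotent
cluster algebra. A determinantal identity relating them turns out to
be the exchange relation at a sink or source. This yields the
sink-recurrence used in \cite{GLSBS,GLSB} without braid varieties,
which are not available as models in Kac--Moody type.

Section~\ref{sec:prelim} lists the results that we quote.
Section~\ref{sec:seed} studies the Richardson seed, and
Section~\ref{sec:unfold} treats $\sC_w$. Both theorems are proved in
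Section~\ref{sec:final}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Root and word conventions}

Let $C=(c_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan
matrix, with $c_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$ and
$\delta_i=(\alpha_i,\alpha_i)/2\in\ZZ_{>0}$. We use the usual notation
$W$, $\Delta_\pm$, $Q_\pm$, $\varpi_i$. Let $\sx_i(t),\sy_i(t)$ be the
simple root subgroups of the Kac--Moody group, and put
$\bar s_i=\sx_i(-1)\sy_i(1)\sx_i(-1)$. These elements define a lift
$\bar w$ of each $w\in W$. Let $N$ be the pro-unipotent group of the
positive nilpotent algebra $\mathfrak n$. Its coordinate ring $\CC[N]$
is the $Q_+$-graded dual of $U(\mathfrak n)$.

For a dominant weight $\lambda$, let $u_{w\lambda}=\bar wu_\lambda$ be
the extremal vectors of $V(\lambda)$. The contravariant form defines
minors $\Delta_{\mu,\nu}(n)=(u_\mu,nu_\nu)$ on $N$. If $vs_i>v$ and
$us_i>u$, then \cite{FZ99,GLS}
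\begin{equation}\label{eq:det}
 \Delta_{v\varpi_i,u\varpi_i}\Delta_{vs_i\varpi_i,us_i\varpi_i}
 =\Delta_{v\varpi_i,us_i\varpi_i}\Delta_{vs_i\varpi_i,u\varpi_i}
 +\prod_{j\neq i}\Delta_{v\varpi_j,u\varpi_j}^{-c_{ji}}.
\end{equation}

Fix a reduced word $\bfi=(i_1,\ldots,i_r)$ of $w$, and put
$w_{\leq k}=s_{i_1}\cdots s_{i_k}$. Let $k^+$ and $k^-$ be the next and
previous positions of color $i_k$, with boundary values $r+1$ and $0$.
Let $k(l)$ be the last position $\leq k$ of color $l$, or $0$ if there
is none. For $v\leq w$, set $v_{\leq0}=e$. A position $k$ is
\emph{selected} if $s_{i_k}$ is a left descent of $v_{\leq k-1}^{-1}v$.
In that case $v_{\leq k}=v_{\leq k-1}s_{i_k}$, and otherwise
$v_{\leq k}=v_{\leq k-1}$. The selected positions form the leftmost
reduced subexpression for $v$.

\subsection{Invariant rings and the geometric localization}

Let $N(w)$ and $N'(w)$ be the subgroups of $N$ with roots
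$\Delta_+\cap w\Delta_-$ and $\Delta_+\cap w\Delta_+$. Let
$\cI_{w,v}\subset\CC[N]$ consist of the functions invariant under
$N(v)$ on the left and $N'(w)$ on the right. Put $\cI_w=\cI_{w,e}$ and
\[
 g_k=\sx_{i_1}(z_1)\bar s_{i_1}\cdots\sx_{i_k}(z_k)\bar s_{i_k}.
\]
Evaluation at $g_r\bar w^{-1}\in N(w)$ identifies $\cI_w$ with the
coordinate ring $\CC[z_1,\ldots,z_r]$ of the Schubert cell. The $z_k$
are homogeneous, and
\begin{equation}\label{eq:minor}
 \Delta_{\mu,w_{\leq k}\lambda}=(u_\mu,g_ku_\lambda).
\end{equation}

For $v\in W$, put $d_i=d_i(w,v)=\Delta_{v\varpi_i,w\varpi_i}$. The
locus in the Schubert cell where no $d_i$ vanishes is its intersection
with $\bar vB^-B^+/B^+$. It is $N(v)$-equivariantly isomorphic to
$N(v)\times\Rwv$, by the factorization of $\bar vN^-\bar v^{-1}$ into
its positive and negative parts; see \cite{Ku}. Thus all $d_i$ are
nonzero if and only if $v\leq w$, and then
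\begin{equation}\label{eq:geom}
 \cI_{w,v}[d_i^{-1}\mid i\in I]\simeq\CC[\Rwv],\qquad
 \operatorname{trdeg}\cI_{w,v}=\ell(w)-\ell(v).
\end{equation}

\subsection{Seeds and frozen variables}

All seeds are skew-symmetrizable, with an extended exchange matrix
$(b_{jk})$ of full rank. Classical seeds are defined over $\CC$ and
quantum seeds over $\KK$. For mutable $k$, let $b_k$ be the $k$-th
column and put $\hy_k=x^{b_k}$. In a quantum seed, $\hy_k$ commutes
with $x_j$ for $j\neq k$, and commutes with $x_k$ up to a nontrivial
power of $q$. Clusters include the frozen variables.

Let $\cT(\Sigma)$ be the Laurent polynomial ring, or quantum torus, of
$\Sigma$. Then $\cU^{\loc}(\Sigma)$ is the intersection of these rings
over the mutation class. Its subalgebra $\cU(\Sigma)$ consists of the
elements with no negative frozen exponents in one seed, or equivalently
in every seed. We use three known facts, the last two only for
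classical seeds.

\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} \cite{BFZ,BZ}
One has $\cU^{\loc}(\Sigma)=\cT(\Sigma)\cap\bigcap_k\cT(\mu_k\Sigma)$.
An element of $\cT(\Sigma)$ lies in $\cT(\mu_k\Sigma)$ exactly when,
for all $n>0$, its component of degree $-n$ in $x_k$ is $(x_k')^n$
times a Laurent polynomial in the other variables. Acyclic seeds
satisfy $\cA^{\loc}=\cU^{\loc}$.

\item\label{S2} \cite{CL}
If the expansion of a cluster variable has no negative power of $x_k$,
then it lies in a common cluster with $x_k$. Variables which pairwise
lie in common clusters all lie in one cluster. Two seeds containing a
given set of variables are connected, up to relabeling, by mutations
that keep these variables.

\item\label{S3} \cite{FZ07,GHKK,NZ}
Each cluster variable is uniquely $x^gF(\hy)$, where $F$ is a
polynomial with nonnegative coefficients and constant term $1$.
A seed $\Sigma[1]$ in the mutation class of $\Sigma$ is a \emph{shift}
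of $\Sigma$ if its mutable variables are $x_l^{-1}F_l(\hy)$, up to
frozen Laurent monomials. It then has the same principal part as
$\Sigma$, its $\hy$-variables are
$\hy_l^{-1}\prod_jF_j(\hy)^{b_{jl}}$, and $\mu_k(\Sigma[1])$ is a shift
of $\mu_k\Sigma$; see also \cite[Section~5.1]{Qin17}.
\end{enumerate}

By \ref{S1}, a Laurent monomial that belongs to $\cU(\Sigma)$ has
nonnegative exponents. It follows that cluster variables are
irreducible in $\cU(\Sigma)$.

The \emph{unipotent seed} $\cS=\cS_{\bfi}$ has variables
$x_k=\Delta_{\varpi_{i_k},w_{\leq k}\varpi_{i_k}}$, $1\leq k\leq r$.
A position $k$ is mutable if $k^+\leq r$, and then
\begin{equation}\label{eq:column}
 b_k=\bfe_{k^-}-\bfe_{k^+}
   +\sum_{l\neq i_k}c_{l,i_k}\bigl(\bfe_{k(l)}-\bfe_{k^+(l)}\bigr),
 \qquad \bfe_0=0.
\end{equation}
This is the negative of the matrix in \cite{Bi1}, so the exchange
relations are the same. The normalized quantum minors give a quantum
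seed $\cS^q$.

\subsection{Quiver Hecke categories}

Let $R$ be the quiver Hecke algebra over a field $\Bbbk$ attached to
polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$, $i\neq j$ \cite{KL,Ro}. The
usual conditions say that $Q_{ij}(u^{\delta_i},v^{\delta_j})$ is
homogeneous of degree $-\delta_ic_{ij}$, with nonzero extreme
coefficients. We denote the generators by $e(\nu)$, $\xi_k$ and
$\tau_l$. Modules are finite-dimensional and graded unless stated
otherwise.

The Grothendieck ring of $R$ is the integral quantum coordinate ring of
$N$. At $q=1$, the class of $M$ is the functional
$e_{\nu_n}\cdots e_{\nu_1}\mapsto\dim e(\nu)M$ on $U(\mathfrak n)$.
Simple modules are absolutely simple, and their specialized classes
form a basis of $\CC[N]$.

The category $\sC_{w,v}$ consists of the modules $M$ such that
$e(\beta,\gamma)M\neq0$ implies $\beta\in wQ_-$ and $\gamma\in vQ_+$.
Put $\sC_w=\sC_{w,e}$. The first four facts below hold for arbitrary
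$R$.

\begin{enumerate}[label=\textup{(K\arabic*)}]
\item\label{K1} \cite[Proposition~2.16 and Theorem~2.20]{KKOP18}
The category $\sC_{w,v}$ is closed under subquotients, extensions and
convolution. An element of $K_q(\sC_w)$ lies in $K_q(\sC_{w,v})$ if and
only if its restriction to bidegree $(\beta,\gamma)$ vanishes whenever
$\gamma\notin vQ_+$. Moreover $\Kcl(\sC_{w,v})\subset\cI_{w,v}$.

\item\label{K2} \cite[Section~4]{KKOP18}, \cite[Section~3]{KKOP21}
Nonzero quantum minors are classes of simple modules, called
determinantial. The module $M(w_{\leq k}\lambda,v_{\leq k}\lambda)$,
with specialized class $\Delta_{v_{\leq k}\lambda,w_{\leq k}\lambda}$,
lies in $\sC_{w,v}$. All convolution products of the modules
$M(w_{\leq k}\varpi_{i_k},\varpi_{i_k})$ are simple.

\item\label{K3} \cite{KKOP21}, \cite[Section~4]{KKOP23}
Put $\mathsf D_i=M(w\varpi_i,v\varpi_i)$. For $M\in\sC_{w,v}$ of root
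degree $\beta$, one has
$\mathsf D_i\circ M\simeq q^{\chi_i(\beta)}M\circ\mathsf D_i$ with
$\chi_i$ linear, and this module is simple if $M$ is simple. The
localization $\Cloc$ at the $\mathsf D_i$ is an abelian monoidal
category of finite length. The functor $\sC_{w,v}\to\Cloc$ is exact and
preserves simple objects, and
$K_q(\Cloc)=K_q(\sC_{w,v})[[\mathsf D_i]^{-1}\mid i\in I]$.
See also the account in \cite[Section~5.3]{Bi1}.

\item\label{K4} \cite{GY}
One has $K_q(\sC_w)=\cA(\cS^q)=\cU(\cS^q)$. At $q=1$ this gives
$\cI_w=\cA(\cS)$, which equals $\cU(\cS)$ because it is factorial.

\item\label{K5} \cite{KKKO}
Suppose that $C$ is symmetric, $\Bbbk=\CC$, and
$Q_{ij}=(u-v)^{-c_{ij}}$ for $i<j$ in some total order on $I$. Then the
cluster variables of $\cS$ are specialized classes of modules.
\end{enumerate}

\section{Restricted seeds and the Richardson seed}\label{sec:seed}

\subsection{Freezing and deletion}

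Let $J$ be a set of vertices of a seed $\Sigma$. The
\emph{restriction} $\Sigma|_J$ has variables $x_j$, $j\in J$. Its
mutable vertices are the mutable $k\in J$ with $b_{jk}=0$ for all
$j\notin J$. Restriction is transitive, preserves full rank and
compatibility, and commutes with mutation at these vertices.

\begin{lemma}\label{lem:restrict}
For a classical or quantum seed,
$\cU(\Sigma|_J)=\cU(\Sigma)\cap\cT(\Sigma|_J)$.
\end{lemma}
\begin{proof}
Apply \ref{S1} to $f\in\cT(\Sigma|_J)$ and a mutable vertex $k$ of
$\Sigma$. If $k\notin J$, there is no condition. If $k$ is mutable in
$\Sigma|_J$, the conditions for the two seeds coincide. Otherwise
$k\in J$ and $b_{jk}\neq0$ for some $j\notin J$. Every nonzero multiple
of $(x_k')^n$ then involves two different powers of $x_j$. So the
condition says that $f$ has no negative power of $x_k$, as required of
a frozen variable of $\Sigma|_J$.
\end{proof}

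\begin{lemma}\label{lem:face}
Fix a mutation class of classical seeds, and let $\Sigma$ belong to it.
\begin{enumerate}
\item The seed $\Sigma|_J$ depends only on the set $\{x_j\mid j\in J\}$.
\item If a subset $Y$ of a cluster of this class lies in
$\cU(\Sigma|_J)$, then $Y$ is contained in a cluster obtained from
$\Sigma|_J$ by mutations.
\end{enumerate}
\end{lemma}
\begin{proof}
A mutation outside $J$ does not change a column $b_k$, $k\in J$, that
is supported in $J$. The same holds for the inverse mutation, so
$\Sigma|_J$ is unchanged. Now (i) follows from \ref{S2}.

Let $Z$ be the set of variables of $\Sigma$ other than the mutable
variables of $\Sigma|_J$. No element of $Y$ involves a negative power
of an element of $Z$. By \ref{S2}, the set $Y\cup Z$ lies in a cluster
reached by mutations at mutable vertices of $\Sigma|_J$. The variables
with labels outside $J$ are unchanged, and do not lie in
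$\cU(\Sigma|_J)$. So $Y$ has its labels in $J$.
\end{proof}

We call an algebra of the form $\cU(\Sigma|_J)$ a \emph{face} of the
mutation class. By Lemma~\ref{lem:face}, a face carries a well-defined
mutation class of seeds, and the size of its clusters is its
transcendence degree. Moreover:
\begin{equation}\label{eq:nest}
 \parbox{0.84\textwidth}{if $\cR'\subset\cR$ are faces, each cluster of
 $\cR'$ extends to a cluster of $\cR$, and its seed is the restriction
 of the seed of any such extension.}
\end{equation}
By \eqref{eq:column}, $\cS|_{[1,r-1]}$ is the unipotent seed of
$(i_1,\ldots,i_{r-1})$. Hence faces of $\cI_{w_{\leq r-1}}$ are faces
of $\cI_w$.

\subsection{M\'enard's mutation sequence}

Let $k$ be a selected position, and let $k_1<\cdots<k_n$ be all the
positions of its color. Suppose that, among those $\leq k$, exactly
$\gamma$ are selected and $b$ are not. The block attached to $k$
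mutates at $k_{b+1},\ldots,k_{n-\gamma}$, in this order. Let
$\widetilde M$ perform the blocks in increasing order of $k$. Obtain
$J\subset[1,r]$ by removing, in each color, as many final positions as
there are selected positions. Following \cite{Me,Bi1,BY,Bi2}, put
\[
 \Sigma_{w,v}=\widetilde M(\cS)|_J,\qquad
 \Sigma^q_{w,v}=\widetilde M(\cS^q)|_J.
\]

We argue by removing the first letter $i=i_1$. Put $w'=s_iw$ and
$\bfi'=(i_2,\ldots,i_r)$, keep the positions $2,\ldots,r$, and identify
$\cI_{w'}$ with $\CC[z_2,\ldots,z_r]$. Primes refer to $\bfi'$, so that
$g_k=\sx_i(z_1)\bar s_ig_k'$. Let $\mu\in W\lambda$ satisfy
$\langle\alpha_i^\vee,\mu\rangle\geq0$. Then $\sx_i(t)$ fixes $u_\mu$
and $\sy_i(t)$ fixes $u_{s_i\mu}=\bar s_iu_\mu$. Since
$\sx_i(1)\bar s_i=\sy_i(1)\sx_i(-1)$, we obtain
\begin{align}
 (u_{s_i\mu},g_ku_\lambda)&=(u_\mu,g_k'u_\lambda),\label{eq:F}\\
 (u_\mu,g_ku_\lambda)|_{z_1=1}&=(u_\mu,\sx_i(-1)g_k'u_\lambda).
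 \label{eq:K}
\end{align}
The next lemma is standard; compare \cite[Section~13]{GLS}.

\begin{lemma}\label{lem:row}
Let $1=k_1<\cdots<k_n$ be the positions of color $i$. Mutate
$\cS_{\bfi}$ at $k_1,\ldots,k_{n-1}$ and restrict to the complement of
$k_n$. The result is $\cS_{\bfi'}$, with the label $k_j$ standing for
the position $k_{j+1}$.
\end{lemma}
\begin{proof}
Put $k_0=0$. By induction on $j$, the column of $k_j$ just before its
mutation is
\[
 -\bfe_{k_{j-1}}-\bfe_{k_{j+1}}-\sum_{l\neq i}c_{li}\bfe_{k_{j+1}(l)}.
\]
So the exchange relation is \eqref{eq:det} with $v=e$ and
$u=w_{\leq k_{j+1}-1}$. The new variable is
$\Delta_{s_i\varpi_i,w_{\leq k_{j+1}}\varpi_i}$. By \eqref{eq:F}, all
retained variables are as claimed.

For $j\leq n-2$, the final column of $k_j$ is
$\bfe_{k_{j-1}}-\bfe_{k_{j+1}}
+\sum_{l\neq i}c_{li}(\bfe_{k_{j+1}(l)}-\bfe_{k_{j+2}(l)})$.
The column of $k_{n-1}$ has a nonzero entry in row $k_n$, so this
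vertex becomes frozen. Finally, let $k$ be mutable of color $l\neq i$,
with $k(i)=k_a$ and $k^+(i)=k_b$. Only the part of its column in rows
of color $i$ changes. After the mutation at $k_j$, $a\leq j<b$, this
part is $c_{il}(\bfe_{k_{a-1}}-\bfe_{k_j}+\bfe_{k_{j+1}}-\bfe_{k_b})$.
It ends as $c_{il}(\bfe_{k_{a-1}}-\bfe_{k_{b-1}})$. These are the
columns \eqref{eq:column} for $\bfi'$.
\end{proof}

In symmetric type, part (i) of the following proposition is proved in
\cite{Bi2,KKOP26}. The two cases of our induction are commutative
analogues of the reflection functors and the operators $\mathcal K_i$
of \cite{KKOP26}.

\begin{proposition}\label{prop:minors}
Let $v\leq w$.
\begin{enumerate}
\item Each $\Delta_{v_{\leq k}\lambda,w_{\leq k}\lambda}$ is a monomial
in the variables of $\Sigma_{w,v}$, and each of these variables occurs
in one such monomial.
\item We have $\cI_{w,v}=\cU(\Sigma_{w,v})$. In particular,
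$\cI_{w,v}$ is a face of $\cI_w$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) We induct on $r$. Suppose that position $1$ is selected. Then
$\widetilde M$ is the sequence of Lemma~\ref{lem:row}, followed by the
sequence for $(\bfi',s_iv)$. Thus $\Sigma_{w,v}=\Sigma_{w',s_iv}$ as
seeds of polynomials in the $z_k$. The two families of minors agree by
\eqref{eq:F}.

Suppose that position $1$ is not selected. Then $\widetilde M$ is the
sequence for $(\bfi',v)$, and $J=J'\cup\{1\}$ with
$x_1=z_1=\Delta_{\varpi_i,s_i\varpi_i}$. Define
$\kappa:\cI_w\to\cI_{w'}$ by setting $z_1=1$ and then translating on
the left by $\sx_i(1)$. By \eqref{eq:K},
\[
 \kappa(\Delta_{\mu,w_{\leq k}\lambda})=\Delta_{\mu,w'_{\leq k}\lambda}
 \qquad\text{if }\langle\alpha_i^\vee,\mu\rangle\geq0.
\]
This applies to the variables of $\cS_{\bfi}$. It also applies to
$\mu=v_{\leq k}\lambda$, because $s_iv>v$. The matrix of $\cS_{\bfi'}$
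is that of $\cS_{\bfi}$ without the vertex $1$. Hence $\kappa$ sends the
variables $x_j$, $j\in J'$, of $\Sigma_{w,v}$ to those of
$\Sigma_{w',v}$.

By induction, $\Delta_{v_{\leq k}\lambda,w_{\leq k}\lambda}$ therefore
agrees at $z_1=1$ with a monomial in these $x_j$. Both polynomials are
homogeneous, so their ratio is an integer power of $z_1$. The exponent
is nonnegative, since the minor lies in $\cU(\cS)$.

(ii) The minors in (i) lie in $\cI_{w,v}$ by \ref{K1} and \ref{K2}.
Factors of an invariant of the unipotent group $N(v)$ are invariant.
So $x_j\in\cI_{w,v}$ for $j\in J$, and
$\cI_w\cap\cT(\Sigma_{w,v})\subset\cI_{w,v}$. Conversely, every
$f\in\cI_{w,v}$ is algebraic over $\CC(x_j\mid j\in J)$ by
\eqref{eq:geom}. Its Laurent expansion in $\widetilde M(\cS)$ therefore
involves no other variables. Now apply \ref{K4} and
Lemma~\ref{lem:restrict}.
\end{proof}

\section{Unfolding and arbitrary quiver Hecke algebras}
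\label{sec:unfold}

\subsection{Folding of cluster variables}

An \emph{unfolding} of $C$ is a symmetric generalized Cartan matrix
$\tilde C$ on a finite set $\tilde I=\bigsqcup_{i\in I}\tilde I_i$,
with nonempty fibers, such that $\tilde c_{ab}=0$ for distinct $a,b$ in
one fiber and
\begin{equation}\label{eq:unfolding}
 \sum_{a\in\tilde I_i}\tilde c_{ab}=c_{ij}\qquad(b\in\tilde I_j).
\end{equation}
The sums of the Chevalley generators over the fibers satisfy the
relations for $C$. Dually, $e_i\mapsto\sum_{a\in\tilde I_i}e_a$ gives a
homomorphism $\pi:\CC[\tilde N]\to\CC[N]$.

Replace each letter of $\bfi$ by its fiber. This gives a word
$\tilde\bfi$ with positions $(k,a)$, $a\in\tilde I_{i_k}$. The map
$\alpha_a\mapsto\alpha_i$ intertwines $\prod_{a\in\tilde I_i}s_a$ with
$s_i$. It sends the root sequence of $\tilde\bfi$ to positive roots, so
$\tilde\bfi$ is reduced. Let $\tilde\cS$ be its unipotent seed, and let
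$\PP$ be the group of Laurent monomials in the frozen variables of
$\cS$.

Folding of unipotent cluster structures is studied in \cite{De,Mc,JO}.
We prove directly the statement that we need.

\begin{proposition}\label{prop:fold}
For every cluster variable $x$ of $\cS$ there is a cluster variable
$\tilde x$ of $\tilde\cS$ with $\pi(\tilde x)\in\PP x$.
\end{proposition}
\begin{proof}
Write $\tilde l$ for a label $(l,a)$ over $l$. Say that a seed
$\tilde\Sigma$ \emph{covers} $\Sigma$ if
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\pi(\tilde x_{\tilde l})\in\PP x_l$ for all $\tilde l$;
\item $\pi(\hy_{\tilde l})=\hy_l$ for all mutable $\tilde l$;
\item no two mutable labels in one fiber are adjacent.
\end{enumerate}
Conditions (a) and (b) imply
\begin{equation}\label{eq:sum}
 \sum_{\tilde k\text{ over }k}\tilde b_{\tilde k\tilde l}=b_{kl}
 \qquad(k,l\text{ mutable}).
\end{equation}
We show that each seed $\Sigma$ in the class of $\cS$ has a cover
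$\tilde\Sigma$ in the class of $\tilde\cS$ such that $\tilde\Sigma[1]$
covers $\Sigma[1]$.

\smallskip\noindent\emph{Step 1: the initial seeds.}
Apply Lemma~\ref{lem:row} $r$ times, keeping the deleted variables.
This gives a seed whose mutable variables are
\[
 \theta_l=(u_\lambda,g_l^{-1}g_ru_\lambda)
 =\Delta_{w_{\leq l}\lambda,w\lambda},
 \qquad\lambda=\varpi_{i_l},\quad l^+\leq r.
\]
The top term in $z$ of $(u_\lambda,\sx_j(z)\bar s_jgu_\lambda)$ is
$z^{\langle\alpha_j^\vee,\lambda\rangle}(u_\lambda,gu_\lambda)$. So, in
the lexicographic order with $z_1>\cdots>z_r$, the leading monomials of
$x_l$ and $\theta_l$ are the products of the $z_t$ of color $i_l$ with
$t\leq l$ and $t>l$, respectively. By \eqref{eq:column}, the leading
monomial of each $\hy_k$ is smaller than $1$. Hence
$\theta_l=x_{r(i_l)}x_l^{-1}F_l(\hy)$, and this seed is a shift
$\cS[1]$. The same applies to $\tilde\cS$.

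For $a\in\tilde I_i$, the highest weight vector of $V(\varpi_a)$
generates $V(\varpi_i)$ under the summed generators. Thus
$\pi(\tilde x_{\tilde l})=x_l$ and
$\pi(\tilde\theta_{\tilde l})=\theta_l$. By \eqref{eq:column} and
\eqref{eq:unfolding}, $\tilde\cS$ covers $\cS$. We also get
$\pi(\tilde F_{\tilde l}(\hy))=F_l(\hy)$. So $\tilde\cS[1]$ covers
$\cS[1]$, by \ref{S3} and \eqref{eq:sum}.

\smallskip\noindent\emph{Step 2: signs between two fibers.}
Assume the assertion for $\Sigma$. Put $\Sigma'=\mu_k\Sigma$, and let
$\tilde\Sigma'$ be obtained by mutating at all labels over $k$. These
mutations commute by (c). The mutation rule
$\hy_l'=\hy_l\hy_k^{[b_{kl}]_+}(1+\hy_k)^{-b_{kl}}$ and \eqref{eq:sum}
give, for mutable $l\neq k$,
\begin{equation}\label{eq:defect}
 \pi(\hy'_{\tilde k})=\hy'_k,\qquad
 \pi(\hy'_{\tilde l})=\hy'_l(\hy'_k)^{-\epsilon(\tilde l)},\qquad
 \epsilon(\tilde l)=\sum_{\tilde k}[\tilde b_{\tilde k\tilde l}]_+
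 -[b_{kl}]_+\geq0.
\end{equation}
We claim that $\epsilon(\tilde l)=0$.

By \ref{S3}, the $l$-th variable of $\Sigma[1]$ is also the $l$-th
variable of $\Sigma'[1]$. Up to a frozen factor it is therefore
$x_l^{-1}F(\hy')$. Likewise the $\tilde l$-th variable of
$\tilde\Sigma[1]$ is $\tilde x_{\tilde l}^{-1}\tilde F(\hy')$ up to a
frozen factor. Condition (a) for the two covers gives
\[
 \pi(\tilde F(\hy'))=fF(\hy'),\qquad f\in\PP.
\]
By \eqref{eq:defect}, the left side is a Laurent polynomial in the
algebraically independent elements $\hy'_j$. No cancellation occurs in
it, and it contains the monomial $1$. Since $F$ has constant term $1$,
the element $f$ is one of its monomials, and all exponents of $f$ in
the $\hy'_j$ are nonpositive. But every nonconstant monomial of
$\tilde F$ has an image with at least one positive exponent, again by
\eqref{eq:defect}. Hence $f=1$, and no negative exponent occurs on the
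left side.

By \ref{S1} and full rank, the sum of those terms of $\tilde F$ which
are powers of $\hy'_{\tilde l}$ is divisible by $1+\hy'_{\tilde l}$.
It contains $1$, so it also contains a positive power of
$\hy'_{\tilde l}$. The image of that power has no negative exponent.
This proves the claim.

\smallskip\noindent\emph{Step 3: the mutated seeds.}
By the claim and \eqref{eq:sum}, every nonzero
$\tilde b_{\tilde k\tilde l}$ has the sign of $b_{kl}$. So the mutations
over $k$ create no arrow inside a mutable fiber, which gives (c) for
$\tilde\Sigma'$. Condition (b) is \eqref{eq:defect}. Condition (a)
follows from $x_k'=x_k^{-1}x^{[-b_k]_+}(1+\hy_k)$, because
$\sum_{\tilde l}[-\tilde b_{\tilde l\tilde k}]_+=[-b_{lk}]_+$ for
mutable $l$. The shifts have the same principal parts, so the same
argument shows that $\tilde\Sigma'[1]$ covers $\Sigma'[1]$.
\end{proof}

\subsection{Modules with prescribed characters}

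Call a homogeneous element of $\CC[N]$ \emph{effective} for $R$ if it
is the specialized class of an $R$-module. This property is unaffected
by field extensions, since simple modules are absolutely simple.

It suffices to find an ungraded finite-dimensional module $M$ with the
right numbers $\dim e(\nu)M$. Indeed, the grading of $R(\beta)$ is
bounded below. The subspaces $R(\beta)_{\leq m}M$ thus form a finite
filtration, whose associated graded module has the same numbers.

\begin{lemma}\label{lem:closed}
Consider a family of parameters $Q_{ij}$ over an affine scheme of
finite type over $\ZZ$. The set of points at which a given element is
effective is closed.
\end{lemma}
\begin{proof}
This set is the image of the scheme of ungraded representations with
prescribed $\dim e(\nu)M$, so it is constructible. It remains to see
that it is stable under specialization. Let $\mathcal O$ be a valuation
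ring over which the parameters are defined, and let $M$ be a graded
module over its fraction field. The graded pieces of
$R(\beta)_{\mathcal O}$ are finitely generated over $\mathcal O$. So a
homogeneous basis of $M$ generates an $R(\beta)_{\mathcal O}$-stable
lattice. Its reduction has the same character.
\end{proof}

The next lemma is a case of Webster's unfurling \cite{We}. Working over
$\overline{\mathbb F}_p$ makes the unfolded index set finite.

\begin{lemma}\label{lem:unfurl}
Let $\Bbbk=\overline{\mathbb F}_p$, where $p$ divides no $\delta_i$.
There are an unfolding $\tilde C$ and a quiver Hecke algebra $\tilde R$
over $\Bbbk$, with parameters as in \ref{K5}, such that $\pi$ sends
elements effective for $\tilde R$ to elements effective for $R$.
\end{lemma}
\begin{proof}
Choose a finite subgroup $\Omega\subset\Bbbk^\times$ containing the
roots of all the polynomials $Q_{ij}(u^{\delta_i},1)$. Put
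$\tilde I_i=\{(i,\omega^{\delta_i})\mid\omega\in\Omega\}$. For
$a=(i,\zeta)$ and $b=(j,\zeta')$ with $i\neq j$, factoring a binary
form in $1+u$ and $1+v$ gives
\begin{equation}\label{eq:unit}
 Q_{ij}\bigl(\zeta(1+u)^{\delta_i},\zeta'(1+v)^{\delta_j}\bigr)
 \in(u-v)^{m_{ab}}\,\Bbbk[[u,v]]^\times,\qquad m_{ab}=m_{ba}.
\end{equation}
Since $p\nmid\delta_i$, the number $m_{ab}$ is the multiplicity of
$\zeta$ as a root of $Q_{ij}(\,\cdot\,,\zeta')$. This polynomial has
degree $-c_{ij}$, and its roots are $\delta_i$-th powers of elements of
$\Omega$. So $\tilde c_{ab}=-m_{ab}$ defines an unfolding. Order $I$
and $\tilde I$ compatibly, and define $\tilde R$ by this order.

Recall the polynomial representation
$\bigoplus_{\nu\in I^n}\Bbbk[\xi_1,\ldots,\xi_n]e(\nu)$ of $R$
\cite{KL,Ro}. If $\nu_l=\nu_{l+1}$, then $\tau_l$ acts on the summand
$\nu$ by $(\xi_l-\xi_{l+1})^{-1}(s_l-1)$. It acts by $s_l$ if
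$\nu_l<\nu_{l+1}$, and by $Q_{\nu_{l+1},\nu_l}(\xi_l,\xi_{l+1})s_l$ if
$\nu_l>\nu_{l+1}$. Complete each summand at all points
$(\zeta_1,\ldots,\zeta_n)$ with
$\tilde\nu_k=(\nu_k,\zeta_k)\in\tilde I$, and substitute
$\xi_k=\zeta_k(1+\eta_k)^{\delta_{\nu_k}}$. The result is
\[
 \bigoplus_{\tilde\nu\in\tilde I^n}
 \Bbbk[[\eta_1,\ldots,\eta_n]]e(\tilde\nu).
\]
This is the completed polynomial representation of $\tilde R$, on which
the $\eta$-adic completion of $\tilde R$ acts faithfully.

The operators of $R$ belong to this completion. This is clear for
$\xi_k$ and for $e(\nu)=\sum_{\tilde\nu\mapsto\nu}e(\tilde\nu)$. If
$\tilde\nu_l=\tilde\nu_{l+1}$, then $\tau_l$ acts on the summand
$\tilde\nu$ as $\tilde\tau_l$ multiplied by the unit
$(\eta_l-\eta_{l+1})/(\xi_l-\xi_{l+1})$. If $\nu_l\neq\nu_{l+1}$, it is
again a unit multiple of $\tilde\tau_l$, by \eqref{eq:unit}. In the
remaining case $\xi_l-\xi_{l+1}$ is a unit, and $\tau_l$ acts as
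$(\xi_l-\xi_{l+1})^{-1}(\tilde\tau_l-1)$.

Every finite-dimensional graded $\tilde R$-module $M$ thus becomes an
ungraded $R$-module with
$\dim e(\nu)M=\sum_{\tilde\nu\mapsto\nu}\dim e(\tilde\nu)M$. These are
the values of $\pi([M])$.
\end{proof}

\begin{proposition}\label{prop:effective}
Every cluster monomial of $\cS$ is effective for every $R$.
\end{proposition}
\begin{proof}
By convolution, it suffices to treat a cluster variable $x$. First let
$R$ be as in Lemma~\ref{lem:unfurl}, and choose $\tilde x$ by
Proposition~\ref{prop:fold}. By \ref{K5} and Lemma~\ref{lem:closed} over
$\operatorname{Spec}\ZZ$, the element $\tilde x$ is effective for
$\tilde R$. Hence $fx$ is effective for $R$, for some frozen monomial
$f$ with nonnegative exponents. By \ref{K3} with $v=e$, multiplication
by $f$ maps the basis of simple classes of $\cI_w$ injectively into
itself. So $x$ is effective.

All choices of parameters are specializations of a universal family
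over an open subscheme of an affine space over $\ZZ$. We have treated
its closed points of characteristic prime to all $\delta_i$. These are
dense, so Lemma~\ref{lem:closed} finishes the proof.
\end{proof}

\subsection{Simplicity of cluster monomials}

\begin{theorem}\label{thm:ambient}
For every quiver Hecke algebra $R$, the category $\sC_w$ is a monoidal
categorification of $\cA(\cS^q)$.
\end{theorem}
\begin{proof}
In view of \ref{K4}, we must show that quantum cluster monomials are
simple classes, up to powers of $q^{1/2}$. Reality then follows by
doubling the exponents. The initial seed is covered by \ref{K2}.

Assume the assertion for a seed $\Sigma$. For $L\in\sC_w$ and large
$m$, the element $[L]x^m$ is both the class of a module and a linear
combination of the distinct simple classes $x^{m'}$, $m'\geq0$. As in
\cite{HL}, it follows that
\begin{equation}\label{eq:positive}
 \text{the expansion of $[L]$ in $\Sigma$ has coefficients in }
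 \ZZ_{\geq0}[q^{\pm1/2}].
\end{equation}

Let $Z$ be a monomial of $\mu_k\Sigma$ in which $x_k'$ has exponent
$n>0$. By Proposition~\ref{prop:effective}, $Z|_{q=1}$ is the
specialized class of a module $M$. Its composition factors lie in
$\sC_w$, because simple classes are linearly independent. Let $L$ be
one of them. By \eqref{eq:positive}, every exponent occurring in $[L]$
occurs in $Z$. In particular $[L]$ is homogeneous of degree $-n$ in
$x_k$, so \ref{S1} gives $[L]=Zh$ with $h\in\cT(\Sigma)$.

Newton polytopes add under multiplication, and that of $[L]$ is
contained in that of $Z$. Hence $h\in\KK$. The coefficient of $Z$ at a
vertex of its Newton polytope is a power of $q^{1/2}$. Comparing the
coefficients of $[L]$ and $[M]$ there gives
$h\in\ZZ_{\geq0}[q^{\pm1/2}]$ and $h(1)\leq1$. Thus $h$ is a power of
$q^{1/2}$.
\end{proof}

\section{Monoidal realization and localization}\label{sec:final}

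\subsection{The Grothendieck ring before localization}

\begin{lemma}\label{lem:factor}
If $f,g\in K_q(\sC_w)$ are nonzero and $fg\in K_q(\sC_{w,v})$, then
$f,g\in K_q(\sC_{w,v})$.
\end{lemma}
\begin{proof}
Restriction is an algebra homomorphism from the quantum coordinate ring
to its twisted tensor square. The latter is a domain, since it is free
over $\KK$ and specializes to a subring of $\CC[N\times N]$. Let $\phi$
be a linear form that is nonnegative on $vQ_+$. Let $m_\phi(f)$ be the
minimum of $\phi(\gamma)$ over the bidegrees $(\beta,\gamma)$ in which
the restriction of $f$ is nonzero. Then $m_\phi(f)\leq0$, because
$\gamma=0$ occurs, and $m_\phi(fg)=m_\phi(f)+m_\phi(g)$. By \ref{K1},
membership in $K_q(\sC_{w,v})$ means that all $m_\phi$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
A simple module is determined, up to shift, by its specialized class.
So Proposition~\ref{prop:minors}(i) and Theorem~\ref{thm:ambient} show
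that each $[M(w_{\leq k}\lambda,v_{\leq k}\lambda)]$ is a monomial in
$\Sigma^q_{w,v}$, up to a power of $q^{1/2}$. Every variable occurs in
one of them. By \ref{K2} and Lemma~\ref{lem:factor}, these variables
lie in $K_q(\sC_{w,v})$. Clearing denominators and applying
Lemma~\ref{lem:factor} again gives
\[
 K_q(\sC_w)\cap\cT(\Sigma^q_{w,v})\subset K_q(\sC_{w,v}).
\]

For the reverse inclusion we use positivity, as in \cite{Bi2}. Let
$L\in\sC_{w,v}$. By Proposition~\ref{prop:minors}(ii), the expansion of
$[L]$ in $\widetilde M(\cS^q)$ involves no deleted variable at $q=1$.
By \eqref{eq:positive}, it involves none before specialization either.
Now \ref{K4} and Lemma~\ref{lem:restrict} give
$K_q(\sC_{w,v})=\cU(\Sigma^q_{w,v})$.

A cluster monomial of $\Sigma^q_{w,v}$ is a cluster monomial of
$\cS^q$, hence the class of a real simple module. This class lies in
$K_q(\sC_{w,v})$, so the module lies in $\sC_{w,v}$.
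\end{proof}

\subsection{Frozen variables and sink-recurrence}

By Proposition~\ref{prop:minors}, each $d_i(w,v)$ is a product of
cluster variables. These are its prime factors in the polynomial ring
$\cI_w$.

\begin{lemma}\label{lem:frozen}
Every prime factor of $d_i(w,v)$ is frozen in $\Sigma_{w,v}$.
\end{lemma}
\begin{proof}
Up to a power of $q^{1/2}$, the class $[\mathsf D_i]$ is a monomial
$x^m$ in $\Sigma^q_{w,v}$. If $k$ is mutable, its two exchange
monomials have the same root degree. By \ref{K3}, $x^m$ therefore
commutes with $\hy_k$. This forces $m_k=0$.
\end{proof}

Let $B$ be a square skew-symmetrizable matrix. A vertex $y$ is a sink
or source if all nonzero entries of its column have the same sign.
Write $B-y$ for the matrix obtained by removing $y$, and $B-[y]$ for
the one obtained by removing $y$ and its neighbors. Following
\cite{GLSBS}, but allowing sources as well, define the
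\emph{sink-recurrent} matrices as the smallest class with the following
properties. It contains the empty matrix and is closed under mutation,
and it contains $B$ whenever it contains $B-y$ and $B-[y]$ for some
sink or source $y$.

\begin{theorem}\label{thm:sink}
The frozen variables of $\Sigma_{w,v}$ are exactly the prime factors of
$\prod_id_i(w,v)$. The principal part of its exchange matrix is
sink-recurrent.
\end{theorem}
\begin{proof}
We induct on $r$, the case $r=0$ being trivial. Put $i=i_r$, $s=s_i$
and $u=ws$. By the lifting property, every element below $w$ equals $v$
or $vs$ for some $v$ with $v<vs\leq w$ and $v\leq u$. Fix such a $v$.
We prove the theorem for $(w,v)$ and $(w,vs)$ together.

\smallskip\noindent\emph{Step 1: three faces.}
Consider the faces
\[
 \cR=\cI_{w,v},\qquad\cR_1=\cI_{u,v},\qquad\cR_2=\cI_{w,vs}
\]
of $\cI_w$, with frozen sets $\mathsf F,\mathsf F_1,\mathsf F_2$. Both
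$\cR_1$ and $\cR_2$ lie in $\cR$ and have transcendence degree one
less. Put
\[
 a=d_i(u,v),\qquad b=d_i(w,v),\qquad c=d_i(u,vs),\qquad d=d_i(w,vs).
\]
Here $a,b,d$ are nonzero. For $j\neq i$, the minor $d_j$ is the same
for all four pairs. Let $\Gamma$ be the set of prime factors of these
$d_j$. It lies in each of the frozen sets, by Lemma~\ref{lem:frozen}.
Identity \eqref{eq:det} reads
\begin{equation}\label{eq:abcd}
 ad=bc+h,\qquad h\text{ a monomial in }\Gamma.
\end{equation}

The algebra $\cR_1$ consists of the elements of $\cR$ fixed by
$z_r\mapsto z_r+t$. By \eqref{eq:minor}, this substitution sends $b$ to
$b+ta$ and $d$ to $d+tc$. The algebra $\cR_2$ consists of the elements
of $\cR$ fixed by left translation by $\bar v\sx_i(t)\bar v^{-1}$. This
translation sends $a$ to $a+tc$ and $b$ to $b+td$. In particular, $b$
lies in neither subalgebra.

Choose a prime factor $x$ of $b$ outside $\cR_1$. It is frozen in
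$\cR$. By \eqref{eq:nest}, adding $x$ to any cluster of $\cR_1$ gives a
cluster of $\cR$, and in that seed
\begin{equation}\label{eq:F1}
 \mathsf F_1=(\mathsf F\setminus\{x\})\sqcup
 \{\text{mutable neighbors of }x\}.
\end{equation}
By induction, $\mathsf F_1$ consists of $\Gamma$ and the prime factors
of $a$.

\smallskip\noindent\emph{Step 2: the case $vs\not\leq u$.}
Some $d_j(u,vs)$ vanishes, and this can only be $c$. So $ad=h$, and
$a,d$ are monomials in $\Gamma$. Thus $\mathsf F_1=\Gamma$. By
\eqref{eq:F1}, we have $\mathsf F=\Gamma\cup\{x\}$ and the row of $x$
is zero. That row is then zero in every seed of $\cR$.

Since $b\notin\cR_2$ and $\Gamma\subset\cR_2$, we have $x\notin\cR_2$.
So the seeds of $\cR_2$ also arise from seeds of $\cR$ by deleting $x$.
Hence $\mathsf F_2=\Gamma$, and the three faces have the same principal
parts up to mutation. Both assertions follow.

\smallskip\noindent\emph{Step 3: an exchange relation when $vs\leq u$.}
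Now $c\neq0$, and $\cR_1\cap\cR_2=\cI_{u,vs}$ is a face. Fix a cluster
$\bfx$ of it. Both $c$ and $h$ are monomials in $\bfx$.

The translate $a+tc$ has degree one in $t$. So $a$ has exactly one
prime factor $y$ outside $\cR_2$, and it has multiplicity one. All
prime factors of $a$ are frozen in $\cR_1$. By \eqref{eq:nest},
$\bfx\cup\{y\}$ is a cluster of $\cR_1$, and $a=ya_0$ with $a_0$ a
monomial in $\bfx$. In the same way $d=y'd_0$, where $y'\notin\cR_1$,
the set $\bfx\cup\{y'\}$ is a cluster of $\cR_2$, and $d_0$ is a
monomial in $\bfx$.

Neither $y$ nor $y'$ divides $h$. By \eqref{eq:abcd}, neither divides
$b$, so $x,y,y'$ are distinct. Therefore $\bfx\cup\{x,y\}$ and
$\bfx\cup\{x,y'\}$ are two different clusters of $\cR$. By \ref{S2},
$y$ is mutable in $\cR$ and is exchanged with $y'$. Dividing
\eqref{eq:abcd} by $a_0d_0$ gives
\begin{equation}\label{eq:sink}
 yy'=\frac{bc}{a_0d_0}+\frac{h}{a_0d_0}.
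\end{equation}
Both terms are Laurent monomials in $\bfx\cup\{x\}$, so they are the
two exchange monomials. In particular $a_0d_0$ divides $h$. Thus $a_0$,
$d_0$ and the second exchange monomial involve only $\Gamma$. All
mutable neighbors of $y$ occur in the first monomial, as does $x$.
Hence $y$ is a sink or source of the principal part $B$ of the seed of
$\bfx\cup\{x,y\}$.

\smallskip\noindent\emph{Step 4: conclusion when $vs\leq u$.}
We now have $\mathsf F_1=\Gamma\cup\{y\}$. By \eqref{eq:F1},
$\mathsf F=\Gamma\cup\{x\}$, and $y$ is the only mutable neighbor of
$x$. By \eqref{eq:sink}, mutation at $y$ creates no arrow between two
mutable vertices, and none between $x$ and a mutable vertex. Deleting
$x$ from the mutated seed therefore gives
$\mathsf F_2=\Gamma\cup\{y'\}$. This proves the first assertion for
both pairs.

The seeds of $\bfx\cup\{y\}$ in $\cR_1$ and of $\bfx\cup\{y'\}$ in
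$\cR_2$ both have principal part $B-y$. The seed of $\bfx$ in
$\cI_{u,vs}$ has principal part $B-[y]$. These two matrices are
sink-recurrent, by the induction hypothesis for $(u,v)$ and $(u,vs)$.
Hence so is $B$.
\end{proof}

\subsection{The localized category}

The following is Muller's covering argument \cite{Mu}, written so that
it also applies over $\KK$.

\begin{lemma}\label{lem:AU}
A classical or quantum seed with sink-recurrent principal part
satisfies $\cA^{\loc}=\cU^{\loc}$. In the classical case this algebra
is locally acyclic.
\end{lemma}
\begin{proof}
We induct on the construction of the sink-recurrent matrix $B$. We
treat at once all seeds with principal part $B\oplus0_m$, $m\geq0$.
If $B$ is empty, the seed is acyclic and \ref{S1} applies. The
assertion is invariant under mutation.

Let $y$ be a sink or source as in the definition. Freezing $y$ leaves
the principal part $(B-y)\oplus0_m$. Freezing its neighbors leaves
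$(B-[y])\oplus0_{m+1}$. The induction hypothesis applies to both seeds,
and their localized upper cluster algebras contain $\cU^{\loc}$.

Choose $Z=\hy_y^{\pm1}$ so that the mutable neighbors of $y$ have
positive exponents. Then $Z\in\cA^{\loc}$. Frozen variables commute
with all cluster variables up to powers of $q$, so denominators can be
cleared on the left. For $f\in\cU^{\loc}$, the left ideal
\[
 \mathfrak a=\{g\in\cA^{\loc}\mid gf\in\cA^{\loc}\}
\]
therefore contains $x_y^n$ and $Z^n$ for large $n$. It also contains
$(x_y')^nx_y^n$, which is a unit times a polynomial in $Z$ with
constant term $1$. This polynomial and $Z^n$ generate the unit ideal of
the polynomial ring in $Z$. So $1\in\mathfrak a$ and $f\in\cA^{\loc}$.

In the classical case the two freezings are thus the localizations at
$x_y$ and at $Z$, and they cover the spectrum. Local acyclicity follows
by induction.
\end{proof}

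\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and (iii)]
By Theorem~\ref{thm:sink}, inverting the classes $[\mathsf D_i]$ is the
same as inverting the frozen variables. So \ref{K3}, part (i) and
Lemma~\ref{lem:AU} give
\[
 K_q(\Cloc)=\cU^{\loc}(\Sigma^q_{w,v})=\cA^{\loc}(\Sigma^q_{w,v}).
\]
A cluster monomial with arbitrary frozen exponents is a monomial with
nonnegative exponents divided by a product of the $[\mathsf D_i]$. It
is therefore the class of a simple object tensored with an invertible
one, and such an object is simple. The same applies to its square.
This proves (ii).

At $q=1$ we have
$\cA(\Sigma_{w,v})\subset\Kcl(\sC_{w,v})\subset\cI_{w,v}
=\cU(\Sigma_{w,v})$. By Theorem~\ref{thm:sink} and Lemma~\ref{lem:AU},
these inclusions become equalities after inverting the $d_i$, and the
resulting cluster algebra is locally acyclic. Now (iii) follows from
\eqref{eq:geom}.
\end{proof}

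\subsection{An explicit counterexample in type
\texorpdfstring{$A_{11}$}{A11}}

We find a non-real simple module whose root degree is indecomposable
among the degrees of $\sC_{w,v}$. The use of indecomposable weights is
suggested by Fei's work on semi-invariant rings \cite{Fei}.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $N\subset\mathrm{SL}_{12}$, and take, in one-line notation,
\[
 v=[3,2,1,6,5,4,12,11,10,9,8,7],\qquad
 w=[9,10,11,12,7,8,1,2,3,4,5,6].
\]
The tableau criterion gives $v\leq w$. In this type
$\Kcl(\sC_{w,v})=\cI_{w,v}$, and the simple classes are the dual
canonical basis elements contained in it \cite[Proposition~5.1]{Bi1}.

\smallskip\noindent\emph{Step 1: an indecomposable degree.}
The groups $N(v)$ and $N'(w)$ are block diagonal, with block sizes
$(3,3,6)$ and $(6,2,4)$. Invariance under the two blocks of size $6$
means that a function depends only on the submatrix
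$X=(n_{ab})_{a\leq6<b}$. So $\cI_{w,v}$ consists of the polynomials in
$X$ that are invariant under unitriangular row operations within
$\{1,2,3\}$ and $\{4,5,6\}$, and under unitriangular column operations
within $\{7,8\}$ and $\{9,\ldots,12\}$. A root degree records the
degrees in the rows and columns of $X$. By highest weight theory, the
degrees of a nonzero homogeneous invariant increase weakly along each
row block and decrease weakly along each column block.

Let $\beta$ be the degree equal to one in every row and column. Suppose
that $\beta=\beta'+\beta''$, where both summands occur in $\cI_{w,v}$.
Then $\beta'$ is constant on each block. Its total degree lies in
$\{0,3,6\}$ when counted by rows, and in $\{0,2,4,6\}$ when counted by
columns. Hence $\beta'=0$ or $\beta'=\beta$. In degree $\beta$, the
subalgebra generated by the real simple classes is therefore spanned by
the real simple classes of degree $\beta$.

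\smallskip\noindent\emph{Step 2: a non-real simple class.}
Dual canonical basis elements of $\CC[N]$ correspond to the irreducible
representations $Z(\mathfrak m)$ of $p$-adic general linear groups.
Products correspond to parabolic induction, and $n_{a,b+1}$ corresponds
to the segment $[a,b]$; see \cite{LNT}. For $\sigma\in S_6$, put
$\mathfrak m_\sigma=\sum_{a=1}^6[a,12-\sigma(a)]$. The Kazhdan--Lusztig
character formula \cite[Section~10]{LM} gives the corresponding basis
element
\[
 f_\sigma=\sum_{\tau\leq\sigma}\operatorname{sgn}(\sigma\tau)
 P_{\tau,\sigma}(1)\prod_{a=1}^6n_{a,13-\tau(a)},
\]
which has degree $\beta$. By \cite[Theorem~1.2]{LM}, the square
$Z(\mathfrak m_\sigma)\times Z(\mathfrak m_\sigma)$ is irreducible if
and only if $\sigma$ avoids the patterns $3412$ and $4231$.

Take $\sigma=[6,4,3,5,2,1]$. Its subsequence $6,3,5,2$ has pattern
$4231$, so $f_\sigma$ is not real. On the other hand, $\sigma$ is the
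longest element of $(S_4\times S_2)\sigma(S_3\times S_3)$. Hence
$P_{\tau,\sigma}$ depends only on the double coset of $\tau$. It
follows that $f_\sigma$ is multilinear and alternating in each row
block and each column block, so $f_\sigma\in\cI_{w,v}$. By Step~1 and
the linear independence of simple classes, $f_\sigma$ is not in the
subalgebra generated by the real ones.
\end{proof}

\end{document}
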